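# Hamilton–Jacobi equations with junctions of any codimension, without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study coercive, non-convex Hamilton–Jacobi equations whose singular set has strata of arbitrary codimension. On every finite polyhedral complex we prove comparison and existence for general monotone junction conditions, and we classify these conditions by maximal germs. For Hamiltonians that are piecewise continuous on a curved stratification of $\mathbb R^d$, we prove that the vanishing viscosity method converges and we identify the limit. We also prove homogenization for periodic media with interfaces and defects of every codimension.

## 1. Introduction

### 1.1. Previous results

Imbert and Monneau proved a comparison principle and classified junction conditions for quasi-convex Hamiltonians on networks [IM1], and then on half-spaces glued along a hyperplane [IM2]. The vanishing viscosity limit across a hyperplane was identified in [IN, BBCI]. Lions and Souganidis [LS] proved comparison without convexity for Kirchhoff-type conditions, and deduced convergence of the vanishing viscosity method. Non-convex boundary and junction conditions were classified in [G, FIM1, FM], and comparison was extended in [BC, FIM2]. These results concern codimension one. There a blow-up leaves one transversal variable, and the proofs compare real slopes.

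In higher codimension the general theory rests on optimal control and needs convexity [BH, BC, JZ]. Other results use a special structure of the Hamiltonian, as in [CH]. Achdou and Le Bris homogenized point and half-line defects for convex first-order equations [AL1, AL2]. They stress the role of convexity and leave the viscous case open. To our knowledge, convergence of the vanishing viscosity method was unknown even for four general convex Hamiltonians in the four quadrants of the plane.

We remove the restrictions on convexity and on codimension together. Throughout, the equations are autonomous and Lipschitz in the gradient, and sub- and supersolutions are locally Lipschitz.

### 1.2. Junction conditions on polyhedral complexes

Let $X\subset\mathbb R^d$ be the connected union of a finite complex of closed convex polyhedra. These may be unbounded and of different dimensions. Their relative interiors are the *cells*. "Lipschitz" refers to the path metric.

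For a cell $\sigma$, let $T_\sigma$ be its direction space and $X_\sigma$ the tangent cone of $X$ along $\sigma$. The cells of $X_\sigma$ other than $T_\sigma$ correspond to the higher-dimensional cells adjacent to $\sigma$. A *slope* at $\sigma$ is a Lipschitz function $W:X_\sigma\to\mathbb R$ such that
$$W(sy)=sW(y),\qquad W(y+h)=W(y)+W(h)\qquad(s>0,\ h\in T_\sigma).$$
A pair $(\tau,W)$ is a *superjet* of $u$ at $(t_0,x_0)$, $x_0\in\sigma$, if
$$u(t,x)\le u(t_0,x_0)+\tau(t-t_0)+W(x-x_0)+o(|t-t_0|+|x-x_0|).$$
Subjets are defined by the reverse inequality.

Put $\langle W\rangle=\max\{W(y):y\in X_\sigma,\ |y|\le1\}$ and fix $\Lambda>0$. A *junction function* on $\sigma$ is a real function $F_\sigma$ of slopes with
$$F_\sigma(W_2)-F_\sigma(W_1)\le\Lambda\langle W_1-W_2\rangle .\tag{1}$$
Thus $F_\sigma$ is nonincreasing and Lipschitz. We fix one on every cell. On a maximal cell the slopes are linear and $F_\sigma$ is an ordinary Hamiltonian, which we assume coercive.

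We define $u_t+Fu\le a$ and $u_t+Fu\ge a$ (sub- and supersolutions *of level* $a$) by downward induction on the dimension of the cell. At a point of $\mathbb R\times\sigma$:

* $u_t+Fu\le a$ means that $\tau+\min\{F_\sigma(W),\lambda\}\le a$ whenever $(\tau,W)$ is a superjet and $FW\ge\lambda$ on $X_\sigma\setminus T_\sigma$.
* $u_t+Fu\ge a$ means that $\tau+\max\{F_\sigma(W),\lambda\}\ge a$ whenever $(\tau,W)$ is a subjet and $FW\le\lambda$ on $X_\sigma\setminus T_\sigma$.

The level is $0$ when it is not mentioned. On maximal cells this is the Crandall–Lions definition. On networks it is the definition of relaxed solutions in [IM1].

**Theorem A (well-posedness).** *Let $u,v$ be continuous on $[0,\infty)\times X$, and respectively a subsolution and a supersolution for $t>0$. Then*
$$(u-v)(t,x)\le\max_{|y-x|\le\Lambda t}(u-v)(0,y).\tag{2}$$
*Every Lipschitz initial datum has a unique Lipschitz solution.*

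Now fix a non-maximal cell $\sigma$ and the junction functions on the higher-dimensional cells. A *profile* is a pair $(W,\lambda)$, with $W$ a slope at $\sigma$, such that $FW=\lambda$ on $X_\sigma\setminus T_\sigma$. The *germ* $\mathcal G(F_\sigma)$ is the set of profiles with $FW=\lambda$ on all of $X_\sigma$. A set of profiles is *dissipative* if any two of its elements satisfy
$$\lambda_2-\lambda_1\le\Lambda\langle W_1-W_2\rangle .$$

**Theorem B (classification).** *Two junction functions on $\sigma$ have the same sub- and supersolutions on $X_\sigma$ if and only if they have the same germ. The germs are exactly the maximal dissipative sets of profiles.*

For quasi-convex Hamiltonians on a network, the germs are parametrized by the flux limiter of [IM1]. The terminology comes from conservation laws [AKR].

### 1.3. Vanishing viscosity

We say that a Borel function $H(x,p)$ satisfies (H) if
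$$|H(x,0)|\le\Lambda,\qquad |H(x,p)-H(x,p')|\le\Lambda|p-p'|,\qquad \lim_{|p|\to\infty}\inf_xH(x,p)=\infty .\tag{H}$$
Let $A(x)$ be symmetric, bounded, uniformly continuous and uniformly positive definite. Fix $q>d+2$. For bounded uniformly continuous $u_0$, let $u^\varepsilon$ be the $W^{2,1}_{q,\rm loc}$ solution, bounded on bounded time intervals, of
$$u^\varepsilon_t+H(x,Du^\varepsilon)=\varepsilon\operatorname{tr}(A(x)D^2u^\varepsilon),\qquad u^\varepsilon(0,\cdot)=u_0 .\tag{3}$$

Call $H$ *piecewise continuous* if $\mathbb R^d$ is partitioned into strata with the following property. Each point is the origin of a $C^2$ chart in which the strata are locally the cells of a finite complex of polyhedral cones, and on each $d$-dimensional cell $H$ agrees with a function continuous up to the boundary.

Let $T_x$ be the tangent space of the stratum through $x$. Slopes and jets are defined as above, with $(\mathbb R^d,T_x)$ in place of $(X_\sigma,T_\sigma)$. Set $H_x(y,p)=\lim_{r\downarrow0}H(x+ry,p)$, which exists for a.e. $y$, and
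$$P_xw=-\operatorname{tr}(A(x)D^2w)+H_x(y,Dw).$$
A function $w\in W^{2,q}_{\rm loc}(\mathbb R^d)$ is *admissible* at $x$ if $Dw$ and $P_xw$ are bounded and $Dw$ is invariant under translations along $T_x$. It is a *corrector* of the slope $W$ if also $w-W=o(|y|)$ at infinity. Define
$$\underline F(x,W)=\sup_w\ \operatorname*{ess\,inf}P_xw,\qquad \overline F(x,W)=\inf_w\ \operatorname*{ess\,sup}P_xw,$$
where $w$ ranges over the correctors of $W$. An *effective subsolution* satisfies $\tau+\underline F(x,W)\le0$ for all its superjets. An *effective supersolution* satisfies $\tau+\overline F(x,W)\ge0$ for all its subjets.

**Theorem C (vanishing viscosity).** *Let $H$ be piecewise continuous and satisfy* (H). *Then $u^\varepsilon$ converges locally uniformly as $\varepsilon\to0$. Moreover:*

1. *Effective sub- and supersolutions satisfy (2). For Lipschitz $u_0$, the limit is the unique effective solution.*
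2. *Suppose $H$ is convex in $p$. For $p\in T_x$ set*
$$E(x,p)=\inf\{\operatorname{ess\,sup}P_xw:\ w\text{ admissible},\ w(y+h)=w(y)+p\cdot h\ \text{ for }h\in T_x\}.$$
*Then $u$ is an effective subsolution if and only if its restriction to each stratum $S$ is a viscosity subsolution of $u_t+E(x,D_Su)\le0$.*

In the convex case the limit is therefore the largest subsolution for an explicit flux limiter on each stratum. In codimension one the limit does not depend on $A$. In codimension two it can, even for constant $A$ (Section 5.3).

### 1.4. Homogenization with defects

Consider a finite sum
$$H(x,y,p)=\sum_i\mathbf 1_{C_i}(y)\,G_i(x,y,p).\tag{4}$$
Each cone $C_i$ is defined by finitely many homogeneous linear inequalities with rational coefficients. Each $G_i$ is continuous in $x$, uniformly in $y$ and bounded $p$. For some rational subspace $V_i\subset\mathbb R^d$, it is $(\mathbb Z^d\cap V_i)$-periodic in $y$, and it tends to $0$ as $\operatorname{dist}(y,V_i)\to\infty$, locally uniformly in $(x,p)$.

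The terms with $V_i=\mathbb R^d$ describe periodic media that meet along faces, edges and corners. The other terms are defects of any dimension.

**Theorem D (homogenization).** *Let (4) satisfy* (H), *with $(x,y)$ as space variable. Then the solutions of (3) with Hamiltonian $H(x,x/\varepsilon,p)$ converge locally uniformly. The same holds for viscosity solutions with $A=0$ if $H$ is uniformly continuous for bounded $p$.*

### 1.5. Method

There are two main ideas. The first is that a subsolution and a supersolution which violate comparison on a stratum can be separated by a homogeneous solution (Theorem 4). This replaces the analysis of real slopes. The second is that each such separating solution has either a subcorrector or a supercorrector (Proposition 10). We never solve the cell problem, and we never need to know which alternative holds.

We also use blow-ups as in [LS, FIM2], perturbed test functions [E], the sliding method and Perron's method. When a statement has a symmetric counterpart for supersolutions, we give only one of the two.

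## 2. Separation by homogeneous solutions

### 2.1. Laws

Let $w$ be continuous on an open subset of $\mathbb R\times X$. Write $\mathcal Kw\le c$ if
$$g_t-\Lambda|Dg|\le c\quad\text{at every local maximum point of }w-g,\qquad g\in C^1(\mathbb R\times\mathbb R^d).$$
As usual, one may take $g$ smooth and the maximum strict. The inequality is preserved by locally uniform limits and by finite-valued suprema of locally equi-Lipschitz families.

**Lemma 1.** *If $w$ is continuous on $[0,\infty)\times X$ and $\mathcal Kw\le0$ for $t>0$, then $w(t_0,x_0)\le\max_{|y-x_0|\le\Lambda t_0}w(0,y)$.*

*Proof.* For $\eta>0$ and $0\le t<t_0+1$, put
$$g=\frac{\eta}{t_0+1-t}+\chi\Big(\sqrt{|x-x_0|^2+\eta^2}+\Lambda(t-t_0)\Big).$$
Here $\chi\in C^1$ is nondecreasing and vanishes on $(-\infty,\eta]$. It grows so fast that $w-g<w(t_0,x_0)-\eta$ wherever its argument is at least $2\eta$. Since $g_t-\Lambda|Dg|>0$, the maximum of $w-g$ is attained at $t=0$, within distance $\Lambda t_0+2\eta$ of $x_0$. Let $\eta\to0$. ∎

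We describe equations in the manner of Kruzhkov. A *law* $\mathbb H$ on an open set $\Omega\subset X$ consists of two families of pairs $(\varphi,\lambda)$, called *upper* and *lower barriers*. Each $\varphi$ is locally Lipschitz on an open subset of $\Omega$. For locally Lipschitz $u,v$ we define
$$u_t+\mathbb Hu\le a\iff\mathcal K(u-\varphi)\le a-\lambda\ \text{ for all upper barriers},$$
$$v_t+\mathbb Hv\ge b\iff\mathcal K(\varphi-v)\le\lambda-b\ \text{ for all lower barriers},$$
on the common domains. We require *consistency*: lower barriers satisfy $\mathbb H\varphi\le\lambda$. Equivalently, upper barriers satisfy $\mathbb H\varphi\ge\lambda$.

Every law has the following properties.

* **(P1)** Adding $g\in C^1$ to a subsolution of level $a$ gives a subsolution of level $a+\sup(g_t+\Lambda|Dg|)$.
* **(P2)** Subsolutions of level $a$ are stable under limits and suprema of locally equi-Lipschitz families.
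* **(P3)** If a subsolution $u$ of level $a$ is not a supersolution of level $a$ at $z_0$, it can be increased at $z_0$ by an arbitrarily small local modification that remains a subsolution. Independence of time can be preserved.

The first two are immediate. For (P3), there are a lower barrier $(\varphi,\mu)$ and a function $g$ such that $\varphi-g-u$ has a strict local maximum $0$ at $z_0$, with $\mu-g_t+\Lambda|Dg|<a$ there. By consistency and (P1), $\varphi-g$ is a subsolution near $z_0$. Use $\max(u,\varphi-g+\eta)$ near $z_0$, with $\eta>0$ small. If $u$ is independent of time, then $g_t(z_0)=0$ and we may freeze $t$ in $g$.

The law has the *Kato property* if
$$u_t+\mathbb Hu\le a,\quad v_t+\mathbb Hv\ge b\quad\Longrightarrow\quad\mathcal K(u-v)\le a-b .$$
By (P1), it suffices to prove *contact* at each $x\in\Omega$: a local maximum of $u-v$ at a point $(t,x)$ forces $b\le a$.

### 2.2. Conical laws

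In the rest of this section, $X$ is a cone invariant under translations along a subspace $\Sigma\subset X$, the *spine*. Write $x=x'+x''$ with $x'\in\Sigma$ and $x''\perp\Sigma$. We allow $X=\Sigma$. Let $\mathbb H$ be a law on $X\setminus\Sigma$ that has the Kato property and is *conical*, meaning:

* its sub- and supersolutions are invariant under translations along $\Sigma$ and under $u\mapsto u(st,sx)/s$;
* $\mathbb Hu\le\lambda$ implies that $u$ is locally $L(\lambda)$-Lipschitz.

A *profile* is a pair $(W,\lambda)$, with $W$ a slope, such that $\mathbb HW=\lambda$ on $X\setminus\Sigma$. It is *regular* if there are profiles $(W_j^\pm,\lambda_j^\pm)\to(W,\lambda)$, locally uniformly, with
$$W_j^-\le W\le W_j^+,\qquad\lambda_j^-<\lambda<\lambda_j^+ .$$
Ordered slopes agree on $\Sigma$, since they are linear there.

**Lemma 2 (gap and sliding).** *Let $V$ be continuous on $X$, with $\mathbb HV\ge\lambda_2>\lambda_1$. Put $\delta=(\lambda_2-\lambda_1)/(4\Lambda)$.*

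*(a) If $U\le V$ is continuous and $\mathbb HU\le\lambda_1$, then $U\le V-\delta|x''|$.*

*(b) Let $U^s$, for $s$ in an interval, be continuous functions with $\mathbb HU^s\le\lambda_1$. Suppose $|U^{s'}-U^s|\le o(1)|x''|$, uniformly on $X$, as $s'\to s$. If $U^s\le V$ for one $s$, then this holds for all $s$.*

*Proof.* (a) Let $\rho=|\bar x''|>0$ and $g=\delta|x-\bar x|^2/\rho$. In $B_\rho(\bar x)$ we have $\Lambda|Dg|<\lambda_2-\lambda_1$. By the Kato property, $U-V-g$ has no local maximum in $X\cap B_\rho(\bar x)$. Its maximum over the closed ball is thus attained on the sphere, where it is at most $-\delta\rho$.

(b) The set of $s$ with $U^s\le V$ is closed, and it is open by (a). ∎

For $p\in\Sigma$, let $\mathcal X_p$ be the set of Lipschitz functions $p\cdot x'+f(x'')$ with $f(0)=0$.

**Proposition 3 (interpolation).** *Let $U\le V$ belong to $\mathcal X_p$, with $\mathbb HU\le\lambda_1<\lambda_2\le\mathbb HV$. For all but countably many $\lambda\in(\lambda_1,\lambda_2)$ there is a regular profile $(W,\lambda)$ with $U\le W\le V$.*

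*Proof.* Let $U_s(x)=U(sx)/s$, and define $V_s$ likewise. Then
$$|U_{s'}-U_s|\le2\operatorname{Lip}(U)\,\frac{|s'-s|}{s}\,|x''| .$$
Lemma 2(b) gives $U_s\le V$ for all $s>0$. Rescaling gives $U_s\le V_{s'}$ for all $s,s'>0$. Hence $\hat U=\sup_sU_s$ and $\hat V=\inf_sV_s$ are slopes with
$$U\le\hat U\le\hat V\le V,\qquad\mathbb H\hat U\le\lambda_1,\qquad\mathbb H\hat V\ge\lambda_2 .$$

For $\lambda\in(\lambda_1,\lambda_2)$, let $W_\lambda$ be the supremum of the continuous functions $Z$ with $\hat U\le Z\le\hat V$ and $\mathbb HZ\le\lambda$. These functions are $\max(L(\lambda_2),|p|)$-Lipschitz, because a segment either lies in $\Sigma$ or meets it at most once. Their family is invariant under dilations and under $Z\mapsto Z(\cdot+h)-p\cdot h$, $h\in\Sigma$. So $W_\lambda$ is a slope, and $\mathbb HW_\lambda\le\lambda$ by (P2).

Lemma 2(a) gives $W_\lambda<\hat V$ off $\Sigma$. Maximality and (P3) then give $\mathbb HW_\lambda\ge\lambda$.

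Finally, $W_\lambda$ is nondecreasing in $\lambda$. Outside a countable set of $\lambda$, the map $\lambda\mapsto W_\lambda(x)$ is therefore continuous for all $x$ in a countable dense set. By the Lipschitz bound the continuity is locally uniform. At these values of $\lambda$ the profile is regular. ∎

We shall use the following operation. Let $u$ be Lipschitz on $\mathbb R\times X$, with $u(0,0)=0$ and $u\le\tau t+p\cdot x$ on $\mathbb R\times\Sigma$. Set
$$u^\sharp(x)=\sup_{t\in\mathbb R,\ h\in\Sigma}\big[u(t,x+h)-\tau t-p\cdot h\big].\tag{5}$$
Then $u^\sharp\in\mathcal X_p$ and $u\le\tau t+u^\sharp$. By (P1) and (P2), $u_t+\mathbb Hu\le a$ implies $\mathbb Hu^\sharp\le a-\tau$. The symmetric operation, with an infimum, is written $v_\sharp$.

A *blow-up* of $u$ at a point $z_0$ of $\mathbb R\times\Sigma$ is a locally uniform limit of $(u(z_0+r\,\cdot)-u(z_0))/r$ along a sequence $r\to0$.

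**Theorem 4 (separation).** *Let $u,v$ be locally Lipschitz on an open set $Q\subset\mathbb R\times X$, with $u_t+\mathbb Hu\le a$ and $v_t+\mathbb Hv\ge b$ off the spine. Suppose that for every regular profile $(W,\lambda)$ at least one of the inequalities*
$$\mathcal K(u-W)\le a-\lambda,\qquad\mathcal K(W-v)\le\lambda-b\tag{6}$$
*holds in all of $Q$. Then $\mathcal K(u-v)\le a-b$ in all of $Q$.*

*Proof.* Suppose that $u-v-g$ has a strict local maximum at a point where $g_t-\Lambda|Dg|>a-b$. Shrink $Q$, replace $u$ by $u-g$, and replace $a$ by $a+\sup_Q(-g_t+\Lambda|Dg|)$. The hypotheses persist. Now $a<b$, and $u-v$ has a strict local maximum.

Write $z=(t,x')$ and $y=x''$. For small $\alpha>0$, the function
$$u(z,y)-v(\zeta,y)-|z-\zeta|^2/(2\alpha)$$
has a local maximum at a nearby point $(\bar z,\bar\zeta,\bar y)$. Keeping $z-\zeta$ fixed, we obtain a local maximum of $u$ minus a translate of $v$. The Kato property off the spine forces $\bar y=0$.

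Put $(\tau,p)=(\bar z-\bar\zeta)/\alpha$. Blow up $u$ at $(\bar z,0)$ and $v$ at $(\bar\zeta,0)$ along the same sequence. The limits are sub- and supersolutions of levels $a$ and $b$ off the spine, and
$$u^0(z,y)-v^0(\zeta,y)\le(\tau,p)\cdot(z-\zeta).$$
Hence $U=(u^0)^\sharp$ and $V=(v^0)_\sharp$ lie in $\mathcal X_p$, with $U\le V$ and $\mathbb HU\le a-\tau<b-\tau\le\mathbb HV$. Proposition 3 gives a regular profile $(W,\lambda)$ such that
$$a<\tau+\lambda<b,\qquad u^0\le\tau t+W\le v^0,$$
with equality at the origin in the last two inequalities.

Each inequality in (6) passes to the blow-up. Testing the first at the origin with $g=\tau t$ gives $\tau+\lambda\le a$. Testing the second with $g=-\tau t$ gives $\tau+\lambda\ge b$. Both are false. ∎

## 3. Proofs of Theorems A and B

Two facts follow from the definition in Section 1.2.

**(F1)** *Property* (P1) *holds pointwise for $F$.* Let $(\tau,W)$ be a superjet of $u+g$ at a point of $\mathbb R\times\sigma$, and let $\xi=Dg$ there. Then $(\tau-g_t,W-\xi\cdot y)$ is a superjet of $u$. Subtracting $\xi\cdot y$ lowers $F_\sigma(W)$ by at most $\Lambda|\xi|$. By downward induction, it also lowers the supersolution level of $W$ off $T_\sigma$ by at most $\Lambda|\xi|$.

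**(F2)** *If $FW\ge\lambda$ off $T_\sigma$ and $F_\sigma(W)\ge\lambda$, then $FW\ge\lambda$ on $X_\sigma$.* Indeed, a subjet $(\tau,W')$ of $W$ on $T_\sigma$ has $\tau=0$ and $W'\le W$. So $F_\sigma(W')\ge\lambda$.

**Lemma 5.** *On an open set where $F$ has the Kato property, its sub- and supersolutions are those of a law. For the open set $X_\sigma\setminus T_\sigma$ this law is conical.*

*Proof.* Take as upper barriers all local time-independent supersolutions, and as lower barriers all such subsolutions, with their levels. By the Kato property this law is consistent, and every $F$-subsolution is a subsolution of it.

Conversely, let $u$ be a subsolution of the law of level $a$. Let $(\tau,W)$ be a superjet at $(t_0,x_0)$, with $x_0\in\rho$ and $FW\ge\lambda$ off $T_\rho$. By (F2), $W(\cdot-x_0)$ is an upper barrier of level $\min\{F_\rho(W),\lambda\}$ near $x_0$. There is $g\in C^1$ with $(g_t,Dg)=(\tau,0)$ at $(t_0,x_0)$ such that $u-W(\cdot-x_0)-g$ has a local maximum there. Hence $\tau+\min\{F_\rho(W),\lambda\}\le a$.

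The invariances are clear. Coercivity gives the Lipschitz bound on maximal cells, and it extends to their closures by continuity. ∎

**Proof of Theorem A.** We prove the Kato property by downward induction on the dimension of $\sigma$. We may work on $X_\sigma$. Off $T_\sigma$ the property is known, so Lemma 5 and Theorem 4 apply.

Let $u,v$ have levels $a,b$, and let $(W,\lambda)$ be a profile. Suppose $F_\sigma(W)\ge\lambda$. The first inequality in (6) holds off the spine by induction. If $u-W-g$ has a local maximum on the spine, then $(0,W)$ is a superjet of $u-g$. So (F1) gives $\lambda\le a-g_t+\Lambda|Dg|$, which is the same inequality. If instead $F_\sigma(W)\le\lambda$, the second inequality in (6) holds. Theorem 4 completes the induction, and Lemma 1 gives (2).

For existence, choose $C$ with $F_\sigma(0)+\Lambda\operatorname{Lip}(u_0)\le C$ on all cells and $F_\sigma\ge-C$ on maximal cells. Every superjet of $u_0$ has $W\ge-\operatorname{Lip}(u_0)|y|$, so $u_0-Ct$ is a subsolution by (1).

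Let $\mathcal A$ be the class of subsolutions $w\ge u_0-Ct$ on $\mathbb R\times X$ with equality for $t\le0$. Every $w\in\mathcal A$ satisfies $w_t\le C$. By (P2),
$$\tilde w(t,x)=\sup_{h\ge0}\,[w(t-h,x)-Ch]$$
also belongs to $\mathcal A$. It satisfies $\tilde w\ge w$ and $|\tilde w_t|\le C$. By coercivity, the functions $\tilde w$ are equi-Lipschitz. Thus $u=\sup\mathcal A$ is a Lipschitz member of $\mathcal A$. By (P3), it is a supersolution for $t>0$. ∎

**Lemma 6 (completeness of germs).** *For each profile $(W,\lambda)$ there is $(G,\mu)\in\mathcal G(F_\sigma)$ such that either $G\le W$ and $\mu\le\lambda$, or $G\ge W$ and $\mu\ge\lambda$. If $\mu=\lambda$, then $G=W$.*

*Proof.* Let $u$ be the solution on $X_\sigma$ with datum $W$. By uniqueness, $u(st,sx)=su(t,x)$ and $u(t,x+h)=u(t,x)+W(h)$ for $h\in T_\sigma$. Hence $u=W-\mu t$ on the spine, for some $\mu$.

Suppose $\mu\le\lambda$, and put $w=u-W+\mu t$. Then $\mathcal Kw\le0$ off the spine and $w=0$ on it. It follows that $\mathcal Kw_+\le0$ everywhere, because a test function touching $w_+$ from above at a zero has $g_t=0$. Lemma 1 gives $u\le W-\mu t$.

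By (2), $u(t+h,\cdot)\le u(t,\cdot)-\mu h$ for $h\geq 0$. The functions $u(t,\cdot)+\mu t$ are equi-Lipschitz and vanish at $0$, so they decrease to a finite limit $G\le W$. The invariances of $u$ make $G$ a slope, and (P2) gives $FG=\mu$ on $X_\sigma$.

The case $\mu\ge\lambda$ is symmetric. If $\mu=\lambda$, both cases apply. ∎

**Proof of Theorem B.** Every germ is dissipative: apply (2) to $W_1-\lambda_1t$ and $W_2-\lambda_2t$ at $(1,0)$.

Suppose a profile $(W,\lambda)$ can be added to $\mathcal G(F_\sigma)$ without losing dissipativity. Take $(G,\mu)$ from Lemma 6, say with $G\le W$ and $\mu\le\lambda$. Then $\lambda-\mu\le\Lambda\langle G-W\rangle=0$, so $(W,\lambda)=(G,\mu)$. Thus germs are maximal.

Conversely, let $\mathcal G$ be maximal dissipative. If it is empty, there are no profiles and nothing to prove. Otherwise use McShane's formula
$$F_\sigma(W)=\inf_{(G,\mu)\in\mathcal G}\big[\mu+\Lambda\langle G-W\rangle\big].$$
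Dissipativity and the subadditivity of $\langle\cdot\rangle$ show that $F_\sigma$ is finite, satisfies (1), and has $F_\sigma(G)=\mu$ on $\mathcal G$. By (F2), $\mathcal G\subset\mathcal G(F_\sigma)$. Maximality gives equality.

Finally, suppose $F_\sigma$ and $F'_\sigma$ have the same germ. Let $u$ be an $F$-subsolution of level $a$ and $v$ an $F'$-supersolution of level $b$. For a profile $(W,\lambda)$, take $(G,\mu)$ from Lemma 6.

If $G\ge W$ and $\mu\ge\lambda$, a local maximum of $u-W-g$ on the spine is also one of $u-G-g$. The Kato property of $F$ then gives the first inequality in (6). In the other case, the Kato property of $F'$ gives the second. So $\mathcal K(u-v)\le a-b$ by Theorem 4.

Letting $v$ range over the upper barriers of $F'$ shows, by Lemma 5, that $u$ is an $F'$-subsolution. The other inclusions are symmetric. The converse implication is trivial. ∎

## 4. A general convergence theorem

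Consider a family of operators
$$P^\varepsilon w=-\varepsilon\operatorname{tr}(A(x)D^2w)+H^\varepsilon(x,Dw).$$
It is a *model of codimension $k$* if $A=A_0$ is constant and $H^\varepsilon(x,p)=H_0(x/\varepsilon,p)$, where $H_0$ satisfies (H) and is periodic under a lattice $\Gamma$ spanning a subspace $\Sigma$ of codimension $k$. We call $\Sigma$ the spine of the model.

A family is *tangent* to this model at $x_0$ if, in some $C^2$ chart centred at $x_0$, we have $A(0)=A_0$ and there are $\xi_\varepsilon\to0$ such that, for every $R$,
$$\lim_{r\to0}\ \limsup_{\varepsilon\to0}\ \operatorname*{ess\,sup}_{|x|<r}\ \sup_{|p|\le R}\Big|H^\varepsilon(x,p)-H_0\Big(\frac{x-\xi_\varepsilon}{\varepsilon},p\Big)\Big|=0 .\tag{7}$$
Recursively, $x_0$ has *type $k$* if the family is tangent there to a model of codimension $k$, all of whose points off the spine have types less than $k$. Type $0$ is the periodic case.

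**Theorem 7.** *Let $A$ be as in (3), let $H^\varepsilon$ satisfy* (H) *uniformly in $\varepsilon$, and suppose every point has a type. Then the solutions of $u^\varepsilon_t+P^\varepsilon u^\varepsilon=0$ with a given bounded uniformly continuous initial datum converge locally uniformly.*

We use the standard theory of strong solutions ([GT, Ch. 9], [L, Ch. VII]): solvability, comparison, interior $W^{2,q}$ estimates and the Krylov–Safonov Harnack inequality. We also use Bony's maximum principle and its parabolic version. These state that a $W^{2,q}_{\rm loc}$ (respectively $W^{2,1}_{q,\rm loc}$) function satisfying an elliptic (parabolic) inequality with continuous coefficients almost everywhere satisfies it in the viscosity sense.

### 4.1. Two estimates

**Lemma 8.** *(a) Let $A$ be as in (3) and let $H$ satisfy* (H). *Suppose $w\in W^{2,q}_{\rm loc}(\mathbb R^d)$ satisfies*
$$|-\operatorname{tr}(AD^2w)+H(x,Dw)|\le N,\qquad\limsup_{|x|\to\infty}w(x)/|x|\le N .$$
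*Then $|Dw|\le C$, where $C$ depends only on $N$, $d$, $q$, and the bounds and moduli in the assumptions on $A$ and $H$.*

*(b) Let $A_0$ be constant and positive definite. There are $\delta_0,C>0$ with the following property. Suppose $|A-A_0|\le\delta\le\delta_0$ on an open set $O$, and $w\in W^{2,q}_{\rm loc}$ satisfies $|Dw|+|\operatorname{tr}(A_0D^2w)|\le N$ on $O+B_3$. Then there is $\chi\in W^{2,q}_{\rm loc}(\mathbb R^d)$ with*
$$\|\chi\|_{C^1}\le C\delta N,\qquad\operatorname{tr}(AD^2(w+\chi))=\operatorname{tr}(A_0D^2w)+\chi\quad\text{in }O .$$
*It is invariant under any translation that preserves $O$, $A$ and $Dw$.*

*Proof.* (a) Choose $M>N$ such that $H\ge N+2$ for $|p|\ge M-1$. Choose $R$ such that $\operatorname{tr}(AD^2(M|x-\bar x|))\le1$ whenever $|x-\bar x|\ge R$.

Fix $\bar x$. The function $w-M|x-\bar x|$ attains its maximum at some point $x_1$. If $|x_1-\bar x|>R$, then $|Dw(x_1)|=M$, so $\operatorname{tr}(AD^2w)\ge2$ near $x_1$. This contradicts Bony's principle. Hence $|x_1-\bar x|\le R$.

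The function $f=w(x_1)+4MR-w$ is nonnegative on $B_{4R}(\bar x)$ and equals $4MR$ at $x_1$. It satisfies $|\operatorname{tr}(AD^2f)|\le\Lambda|Df|+\Lambda+N$. Harnack's inequality bounds $f$ on $B_{2R}(\bar x)$, and the interior estimate bounds $Dw(\bar x)$.

(b) Use uniformly local norms, that is, suprema of norms over unit balls. The operator $1-\operatorname{tr}(A_0D^2)$ is an isomorphism from $W^{2,q}_{\rm uloc}$ to $L^q_{\rm uloc}$, by the exponential decay of its fundamental solution and interior estimates. Extend $A$ by $A_0$ outside $O$. For small $\delta_0$, a Neumann series inverts $1-\operatorname{tr}(AD^2)$ with a uniform bound. Solve
$$\chi-\operatorname{tr}(AD^2\chi)=\mathbf 1_O\operatorname{tr}((A-A_0)D^2w).$$
The right side has norm at most $C\delta N$ by interior estimates. Sobolev embedding gives the bound on $\chi$, and uniqueness gives the invariance. ∎

### 4.2. The law of a family

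Call $(\varphi,\lambda)$ an upper barrier on $O$ if there are functions $\varphi^\varepsilon\in W^{2,q}_{\rm loc}(O)$, defined for **all** small $\varepsilon$, such that
$$\varphi^\varepsilon\to\varphi\ \text{ locally uniformly},\qquad|D\varphi^\varepsilon|+|P^\varepsilon\varphi^\varepsilon|\le C,\qquad P^\varepsilon\varphi^\varepsilon\ge\lambda\ \text{ a.e.}$$
Lower barriers are defined with $P^\varepsilon\varphi^\varepsilon\le\lambda$. Denote the resulting law by $\mathbb H$.

**(V1)** *Let $\varepsilon_n\to0$ be any sequence. If strong solutions of $\partial_tu_n+P^{\varepsilon_n}u_n\le a$ converge locally uniformly to a locally Lipschitz $u$, then $u_t+\mathbb Hu\le a$.*

Indeed, for an upper barrier, $w=u_n-\varphi^{\varepsilon_n}$ satisfies
$$w_t-\varepsilon_n\operatorname{tr}(AD^2w)-\Lambda|Dw|\le a-\lambda$$
almost everywhere, hence in the viscosity sense. Pass to the limit. In particular, the law is consistent.

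**(V2)** *We have $u_t+\mathbb Hu\le a$ if and only if $\psi'(t)\le a-\lambda$ at every local maximum of $u-\varphi-\psi(t)$, for all upper barriers and all smooth $\psi$.*

Indeed, a smooth $g$ is touched from above at $(t_0,x_0)$ by a sum $\psi(t)+h(x)$ of quadratic polynomials. Near $x_0$, the function $\varphi+h$ is an upper barrier of any level below $\lambda-\Lambda|Dh(x_0)|$.

By (V2), sub- and supersolutions do not change when $\Lambda$ is increased, and they are invariant under $C^2$ changes of variables. We may therefore work in charts, enlarging $\Lambda$ as needed.

**(V3)** *The law of a model is conical.*

To translate a barrier by $h\in\Sigma$, translate $\varphi^\varepsilon$ by points of $\varepsilon\Gamma$ tending to $h$. To dilate it, use $\varphi^{s\varepsilon}(sx)/s$. Each linear function $p\cdot x$ is an upper barrier of level $\inf_yH_0(y,p)$. So $\mathbb Hu\le\lambda$ implies $\inf_yH_0(y,Du)\le\lambda$ almost everywhere, which bounds $Du$.

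**Lemma 9 (freezing).** *Let a family be tangent to a model at $0$. Let $(\varphi,\lambda)$ be an upper barrier of the model on $O$, and let $O'\Subset O$. Then $r\varphi(\cdot/r)$ is an upper barrier of the family on $rO'$, of level $\lambda-o(1)$ as $r\to0$.*

*Consequently, blow-ups at $(t_0,0)$ of subsolutions of the family are subsolutions of the model, with the same level. This remains true if both properties are taken off the spine.*

*Proof.* By dilation, $r\varphi(\cdot/r)$ is a barrier of the model, with approximants $\varphi^\varepsilon$ whose bounds do not depend on $r$. Apply Lemma 8(b) to $w(y)=\varphi^\varepsilon(\varepsilon y)/\varepsilon$, with matrix $A(\xi_\varepsilon+\varepsilon y)$, on $(rO'-\xi_\varepsilon)/\varepsilon$. Here $\delta\to0$ as $r\to0$. The functions
$$\varepsilon\,(w+\chi)\big((x-\xi_\varepsilon)/\varepsilon\big)$$
are the required approximants. The loss of level is at most $|\chi|+\Lambda|D\chi|$ plus the error in (7).

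If $u$ is a subsolution of level $a$, its rescalings $u_r$ therefore satisfy $\mathcal K(u_r-\varphi)\le a-\lambda+o(1)$ over $O'$. Let $r\to0$. ∎

### 4.3. The corrector alternative

**Proposition 10.** *Consider a model whose law has the Kato property off the spine, and write $P=P^1$. For every regular profile $(W,\lambda)$ there is $w\in W^{2,q}_{\rm loc}(\mathbb R^d)$ such that:*

* *$Dw$ and $Pw$ are bounded;*
* *$w-W$ is $\Gamma$-periodic, and is $o(|x''|)$ as $|x''|\to\infty$;*
* *either $Pw\ge\lambda$ a.e. in $\mathbb R^d$, or $Pw\le\lambda$ a.e. in $\mathbb R^d$.*

*In particular, $(W,\lambda)$ is an upper or a lower barrier on $\mathbb R^d$. If $H_0$ is invariant along $\Sigma$, then $w-W$ can be taken invariant too.*

*Proof.* Let $(W_j^\pm,\lambda_j^\pm)$ be as in the definition of regularity. These slopes have a common Lipschitz constant $L$. By Lemma 2, $W_j^-<W<W_j^+$ off $\Sigma$.

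*Step 1: a problem with two obstacles.* For an arbitrary sequence $K=(K_j)$ of nonnegative numbers, put
$$f_-=\sup_j(W_j^--K_j),\qquad f_+=\inf_j(W_j^++K_j),\qquad\Pi w=\max(f_-,\min(w,f_+)).$$
The functions $f_-\le W\le f_+$ are $L$-Lipschitz. We solve
$$Pw-\lambda=\Pi w-w,\qquad w-W\ \text{ $\Gamma$-periodic}.\tag{8}$$

Let $\tilde f_\pm$ be mollifications of $f_\pm$ at scale $1$. Then $|\tilde f_\pm-f_\pm|\le L$ and $|P\tilde f_\pm-\lambda|\le C_0$, with $C_0$ independent of $K$. Set $w_\pm=\tilde f_\pm\pm(C_0+L)$.

After subtracting the linear function $W(x')$, we work on the compact set $\{|x''|\le R\}/\Gamma$. There $\Pi w$ is bounded independently of $w$. The Leray–Schauder theorem, the maximum principle and $W^{2,q}$ estimates give a solution of (8) with boundary values $w_-$. Wherever $w>w_+$, we have $Pw-\lambda=f_+-w<-C_0\le Pw_+-\lambda$. So $w\le w_+$ by Bony's principle, and similarly $w\ge w_-$.

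Letting $R\to\infty$ along a subsequence gives a solution of (8) on $\mathbb R^d$ with
$$f_--C_1\le w\le f_++C_1,\qquad|Pw-\lambda|\le C_1,\qquad C_1=C_0+2L .\tag{9}$$
If $H_0$ is invariant along $\Sigma$, perform this construction in the variable $x''$ alone. Lemma 8(a) gives
$$|D(w-W)|\le M,\quad\text{with $M$ independent of }K.\tag{10}$$

*Step 2: each obstacle can be crossed only near the spine.* We claim that for each $j$ there is $R_j$, independent of $K$, such that
$$W_j^--K_j\le w\le W_j^++K_j\quad\text{for }|x''|>R_j .\tag{11}$$

Suppose the lower inequality fails for sequences $K^n$, solutions $w_n$, and points $x_n$ with $r_n=|x_n''|\to\infty$. By periodicity we may take $x_n'$ bounded. Put
$$v_n(x)=\big(w_n(r_nx)+K^n_j\big)/r_n .$$
By (9), $v_n\ge W_j^--C_1/r_n$ everywhere, while $v_n<W_j^-$ at $x_n/r_n$. Using (10), pass to a subsequence with $x_n/r_n\to e\notin\Sigma$ and $v_n\to v$ locally uniformly. Then $v\ge W_j^-$, with equality at $e$.

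Since $W_j^-(e)<W(e)$, we have $v_n<W$ on a fixed neighbourhood of $e$ for large $n$. On its dilate by $r_n$ this gives $w_n<W\le f_+$, so $Pw_n\ge\lambda$ by (8). That is, $P^{1/r_n}v_n\ge\lambda$ near $e$. By (V1), $\mathbb Hv\ge\lambda$ near $e$.

But $W_j^--v$ has a maximum at $e$, and $\mathbb HW_j^-\le\lambda_j^-<\lambda$. This contradicts the Kato property off the spine. The upper inequality in (11) is symmetric.

*Step 3: only one side can be crossed.* Let $D_\Gamma$ be the diameter of a bounded fundamental domain of $\Gamma$ in $\Sigma$. Now choose
$$K_j=M(D_\Gamma+R_j).$$
Suppose that $w(x_1)<f_-(x_1)$ and $w(x_2)>f_+(x_2)$. Then $w(x_1)<W_j^-(x_1)-K_j$ and $w(x_2)>W_l^+(x_2)+K_l$ for some $j,l$. We may put $x_1',x_2'$ in the fundamental domain. By (10) and (11),
$$K_j+K_l<(w-W)(x_2)-(w-W)(x_1)\le M(D_\Gamma+R_j+R_l),$$
which is impossible. So either $w\le f_+$ everywhere or $w\ge f_-$ everywhere. By (8), the first case gives $Pw\ge\lambda$ and the second gives $Pw\le\lambda$.

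Finally, homogeneity gives $|W_j^\pm-W|\le\eta_j|x''|$ with $\eta_j\to0$. So (9) implies $|w-W|\le\eta_j|x''|+K_j+C_1$ for every $j$. Hence $\varepsilon w(\cdot/\varepsilon)\to W$ locally uniformly as $\varepsilon\to0$, without passing to a subsequence. ∎

### 4.4. Proof of Theorem 7

We prove contact at points of type $k$ by induction on $k$, for all families at once. The tangent model has the Kato property off its spine by the induction hypothesis. By Proposition 10, every regular profile is an upper or a lower barrier. So one of the inequalities (6) holds for any subsolution and supersolution of the model. Theorem 4 gives the Kato property of the model on all of $\mathbb R^d$.

Now let $u,v$ be a subsolution and a supersolution of the family, of levels $a,b$. Suppose $u-v$ has a local maximum over the given point. Blow up both along the same sequence. By Lemma 9 we obtain a subsolution and a supersolution of the model whose difference has a maximum at the origin. Hence $b\le a$, which completes the induction.

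Thus $\mathbb H$ has the Kato property, and its sub- and supersolutions satisfy (2).

The solution operators are contractions in the supremum norm. We may therefore assume that $u_0$ is Lipschitz, and replace it by its mollification $u_0^\varepsilon$ at scale $\varepsilon$. Since $|P^\varepsilon u_0^\varepsilon|\le C$, comparison gives $|u^\varepsilon_t|\le C$. Lemma 8(a), applied to $u^\varepsilon(t,\varepsilon\,\cdot)/\varepsilon$ for a.e. $t$, gives $|Du^\varepsilon|\le C$.

By (V1), every subsequential limit solves $u_t+\mathbb Hu=0$ with datum $u_0$. By (2), there is only one such limit. ∎

## 5. Applications

### 5.1. Proof of Theorem C

In a chart adapted to the strata at $x_0$, the Hamiltonian acquires only an extra term $\varepsilon b(x)\cdot p$, with $b$ continuous. So the family is tangent to the model $P_{x_0}$, whose Hamiltonian is $0$-homogeneous and invariant along $\Sigma=T_{x_0}$. Each point of this model off $\Sigma$ lies in a cell of smaller codimension. By induction, every point has a type. Theorem 7 gives convergence.

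**Part 1.** It suffices to show that the effective subsolutions are exactly the $\mathbb H$-subsolutions.

Let $u$ be an $\mathbb H$-subsolution with a superjet $(\tau,W)$ at $(t_0,x_0)$. If $W$ has a corrector with $P_{x_0}w\ge\lambda$, then $(W,\lambda)$ is an upper barrier of the model. A blow-up of $u$ is a subsolution of the model, touched from above by $\tau t+W$. Hence $\tau+\lambda\le0$.

Conversely, let $u$ be an effective subsolution. We argue by induction on the codimension of the strata, so in the chart at $x_0$ we may assume that $u$ is an $\mathbb H$-subsolution off $\Sigma$. Suppose the condition in (V2) fails at $(t_0,x_0)$. Then $u$ is touched from above there by a supersolution $v=\varphi+\psi$ of some level $b>0$.

Take blow-ups $u^0\le v^0$. For the model, $u^0$ is a subsolution off $\Sigma$, and $v^0$ is a supersolution of level $b$ everywhere. We check (6) for these functions, with $a=0$. Let $(W,\lambda)$ be a regular profile, and let $w$ be its corrector from Proposition 10. If $P_{x_0}w\le\lambda$, the second inequality in (6) holds.

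Otherwise $P_{x_0}w\ge\lambda$. We claim that, for each $\eta>0$,
$$\mathcal K(u-W)\le-\lambda+\eta\quad\text{near }(t_0,x_0).$$
Off $\Sigma$ this follows from Lemma 9. Suppose $u-W-g$ has a local maximum at $(t_1,x_1)$, with $x_1\in\Sigma$ close to $x_0$. Put $\xi=Dg(t_1,x_1)$. Then $(g_t,W+\xi\cdot y)$ is a superjet of $u$. Apply Lemma 8(b) on $\mathbb R^d$ with the constant matrix $A(x_1)$. The function $w+\chi+\xi\cdot y$ is a corrector at $x_1$, and it shows that
$$\underline F(x_1,W+\xi\cdot y)\ge\lambda-\eta-\Lambda|\xi| .$$
The effective subsolution inequality now proves the claim.

Blowing up gives $\mathcal K(u^0-W)\le-\lambda$, which is the first inequality in (6). Theorem 4 yields $\mathcal K(u^0-v^0)\le-b$. This is impossible, since $u^0-v^0$ has a maximum at the origin.

**Part 2.** The function $E(x,\cdot)$ is convex. Linear functions bound it above. It is at least $\inf H$, because the mean of $\operatorname{tr}(A(x)D^2w)$ over large balls tends to zero when $Dw$ is bounded. On open strata $E=H$.

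*Necessity.* Let $u$ be a subsolution, and let $(\tau,p)$ be a superdifferential at $(t_0,x_0)$ of its restriction to the stratum. Blowing up and applying (5) gives $U\in\mathcal X_p$ with $\mathbb HU\le-\tau$ on all of $\mathbb R^d$, for the law of the model.

For large $M$, the function $V=p\cdot x'+M|x''|$ lies above $U$. It is smooth off $\Sigma$, so coercivity gives $\mathbb HV\ge1-\tau$ there. Proposition 3 provides regular profiles $(W,\lambda)$ with $W\ge U$ and $\lambda>-\tau$ arbitrarily close to $-\tau$.

Such a profile is not an upper barrier, since $U-W$ has a maximum at $0$. By Proposition 10 it has a corrector with $P_{x_0}w\le\lambda$. Hence $E(x_0,p)\le-\tau$.

*Sufficiency.* We argue by induction on the codimension, for all convex piecewise continuous Hamiltonians. Let $u$ satisfy the inequalities on the strata. Suppose that a superjet $(\tau,W)$ at $(t_0,x_0)$ has a corrector $w$ with $P_{x_0}w\ge\lambda>-\tau$.

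Write $W=p\cdot x$ on $\Sigma$. Then $E(x_0,p)\le-\tau$. Choose $\lambda_1\in(-\tau,\lambda)$ and an admissible $w_0$ with tangential gradient $p$ and $P_{x_0}w_0\le\lambda_1$.

By induction, $u$ is a subsolution off $\Sigma$. Blowing up and applying (5) gives $U\in\mathcal X_p$ with $U\le W$ and $\mathbb HU\le\lambda_1$ off $\Sigma$. Let $W_0\in\mathcal X_p$ be any subsequential limit of $\varepsilon w_0(\cdot/\varepsilon)$. By (V1), $\mathbb HW_0\le\lambda_1$.

By induction, subsolutions of the model off $\Sigma$ are described by one convex inequality with constant coefficients on each cell. For Lipschitz functions these may be read almost everywhere, so such subsolutions form a convex set. Apply Lemma 2 to $(1-s)U+sW_0$ and the upper barrier $W$. We obtain $W_0\le W-\delta|x''|$.

This holds for every limit $W_0$, so $w_0-w\to-\infty$ as $|x''|\to\infty$. Being invariant along $\Sigma$, the function $f=w_0-w$ attains a maximum. This contradicts Bony's principle, because
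$$-\operatorname{tr}(A(x_0)D^2f)-\Lambda|Df|\le\lambda_1-\lambda<0 .\qquad∎$$

### 5.2. Proof of Theorem D

For a sum (4) independent of $x$, let $\Sigma$ be the intersection of all the $V_i$ and of all the hyperplanes defining the $C_i$. This is a rational subspace, and the sum is periodic under $\mathbb Z^d\cap\Sigma$. So it defines a model with spine $\Sigma$.

Given $x_0$, form a sum $H'$ as follows. Freeze $x=x_0$, delete the terms with $x_0\notin V_i\cap\overline{C_i}$, and in the remaining cones keep only the inequalities that are active at $x_0$. The spine $\Sigma'$ of $H'$ contains $x_0$. Choose $x_\varepsilon\in\varepsilon(\mathbb Z^d\cap\Sigma')$ tending to $x_0$. Near $x_0$, the Hamiltonian $H(x,x/\varepsilon,p)$ is close in the sense of (7) to
$$H'(x/\varepsilon,p)=H'((x-x_\varepsilon)/\varepsilon,p).$$
Also $H'$ satisfies (H), being a pointwise limit of translates of $H(x_0,\cdot,\cdot)$.

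The same construction, applied to $H'$ at a point off $\Sigma'$, gives a model with a strictly larger spine. So every point has a type, and Theorem 7 applies.

For $A=0$ we may assume that $u_0$ is Lipschitz. By coercivity, the solutions $u^{\varepsilon,0}$ are $L$-Lipschitz uniformly in $\varepsilon$. Let $u^{\varepsilon,\nu}$ be the solutions for $A=\nu I$, and let $\omega$ be a modulus of continuity of $H$ for $|p|\le L$.

We use the standard estimate of [CL]. The sup- and inf-convolutions of $u^{\varepsilon,0}$ with kernel $|x-y|^2/(2\varepsilon\sqrt\nu)$ are sub- and supersolutions of the viscous equation, up to an error $d\sqrt\nu+\omega(4L\sqrt\nu)$. Hence, for $\varepsilon\le1$,
$$|u^{\varepsilon,\nu}-u^{\varepsilon,0}|\le L^2\sqrt\nu+t\big(d\sqrt\nu+\omega(4L\sqrt\nu)\big).$$
Since $u^{\varepsilon,\nu}$ converges for each $\nu>0$, the family $u^{\varepsilon,0}$ is locally uniformly Cauchy as $\varepsilon\to0$. ∎

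### 5.3. In codimension two the limit depends on the viscosity

On a stratum of codimension one, $A(x)$ enters $P_xw$ through a single positive number. A dilation $w\mapsto cw(\cdot/c)$ removes it, so $\underline F$ and $\overline F$ do not depend on $A$. This fails in codimension two.

In $\mathbb R^2$, take $u_0=\min(|x|,1)$ and the convex Hamiltonian
$$H(x,p)=p_1\operatorname{sgn}x_1+p_2\operatorname{sgn}x_2+\operatorname{sgn}(x_1x_2)+2(|p|-3)_+ .$$

First let $A=I$. For admissible $w$, integration by parts gives $\int P_0w\;e^{-|y_1|-|y_2|}\,dy\ge0$. So $E\ge0$ at the origin, and Theorem C gives $u(t,0)\le0$.

Now let $A$ have diagonal entries $1$ and off-diagonal entries $\rho=-511/512$. Put $s=y_1+y_2$, $r=y_1-y_2$, $\eta=1/32$, and
$$w=-2\sqrt{s^2+\eta^2}+\tfrac18\sqrt{r^2+\eta^2}.$$
Then $|Dw|<3$, $w_{rr}\ge0$, and
$$-\operatorname{tr}(AD^2w)=-2(1+\rho)w_{ss}-2(1-\rho)w_{rr}\le\tfrac14-2w_{rr}.$$

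* Where $y_1y_2<0$, the drift term is at most $2|w_r|\le\frac14$. So $P_0w\le-\frac12$.
* Where $y_1y_2>0$, the drift term is $-4|s|/\sqrt{s^2+\eta^2}$, and $|r|\le|s|$. If $|s|\ge\eta$, this term is at most $-2\sqrt2$. Otherwise $w_{rr}\ge\sqrt2$. In both cases $P_0w\le\frac54-2\sqrt2<-\frac12$.

By (V1), $t/2-2|x_1+x_2|+|x_1-x_2|/8$ is a subsolution. At $t=0$ it lies below $u_0$ on the unit ball. So (2) gives $u(t,0)\ge t/2$ for small $t$, and the two limits differ.

Thus, in codimension two, no junction condition that depends only on the Hamiltonians can describe the vanishing viscosity limit for all $A$.
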